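\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{ThI}{Theorem}
\newtheorem{CoI}[ThI]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bff}{\mathbf f}
\newcommand{\bfg}{\mathbf g}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Null}{Null}
\newenvironment{pf}[1]{\par\medskip\noindent{\bf Proof of #1.}\ }{\qed\par\medskip}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf #1}\ }

\title[Maximal eigenvalue multiplicity on the sphere]{The Maximal Multiplicity of Schr\"odinger Eigenvalues on the Two-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

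\begin{document}

\begin{abstract}
We determine the largest multiplicity of the eigenvalue $\lambda_k$ of a Schr\"odinger operator $-\Delta_h-V$ on $S^2$, where the ground state is $\lambda_0$. It equals $k+1$ for every $k\ge2$. Our first main result is the upper bound. It holds in particular for Laplace--Beltrami operators, for which the best previous bound was $2k-1$. We use the conservation law $\operatorname{div}(f\nabla g-g\nabla f)=0$ to deform the potential, at constant Morse index and nullity, until it bubbles, and we read the index off the bubbles. Our second main result is the construction, on every closed surface, of smooth potentials for which $\lambda_k$ has multiplicity $k+1$.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{DG}, Da Lio and Gianocca extend the Morse index stability theory of \cite{DGR} to critical points $u$ of the Ginzburg--Landau energy. They work with a scalar form
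\[
Q_V(f)=\int_\Sigma\big(|df|_h^2-Vf^2\big)\,dvol_h ,
\]
where $V=\eps^{-2}(1-|u|^2)$, whose kernel contains the components of $u$. Their argument combines two ideas. The conservation law $\operatorname{div}(u\wedge\nabla u)=0$ holds on the whole surface and controls the potential where it concentrates. The index along a concentrating sequence can then be compared with the indices of the limit and of the bubbles.

The conservation law holds for any two functions in the kernel of $Q_V$, whatever $V$ is. In this paper we use it to \emph{produce} bubbles, and we apply this to the multiplicity problem for eigenvalues.

Let $(\Sigma,h)$ be a closed connected Riemannian surface, let $V$ be smooth, and let $\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $-\Delta_h-V$. Denote by $m_k(\Sigma)$ the largest multiplicity of $\lambda_k$ as $h$ and $V$ vary. Cheng \cite{Che} showed that $m_k(\Sigma)$ is finite. Besson \cite{Bes} and Nadirashvili \cite{Nad} gave bounds of the form $2k+C(\Sigma)$, which Kokarev \cite{Kok} extended to singular potentials. Such bounds enter the existence theory of extremal metrics, see \cite{KNPP}. On the sphere, the best result so far is the following. Its second part is due to M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof and Nadirashvili \cite{HHN}; a detailed proof is given by B\'erard and Helffer \cite{BH}. Both papers label the eigenvalues from $1$.

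\begin{ThI}[\cite{Che,HHN,BH}]\label{known}
One has $m_1(S^2)=3$, and $m_k(S^2)\le2k-1$ for $k\ge2$.
\end{ThI}

These bounds come from an eigenfunction vanishing to high order at a point and from Courant's nodal domain theorem. In the other direction, the round sphere gives multiplicities of order $\sqrt k$. To our knowledge neither the coefficient $2$ nor the order $\sqrt k$ has been improved, so that even the growth rate of $m_k(S^2)$ was open. We find the exact value.

\begin{ThI}\label{main}
For every $k\ge2$ one has $m_k(S^2)=k+1$.
\end{ThI}

Write $\Ind(V)$ and $\Null(V)$ for the Morse index and the nullity of $Q_V$ on $W^{1,2}(\Sigma)$. The two halves of Theorem \ref{main} are the following.

\begin{ThI}\label{upper}
Let $h$ be a smooth metric on $S^2$ and let $V\in L^p(S^2)$ for some $p>1$. Then $\Null(V)\le\Ind(V)+2$. If $\Ind(V)\ge3$, then
\[
\Null(V)\le\Ind(V)+1 .
\]
\end{ThI}

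\begin{ThI}\label{lower}
On every closed connected Riemannian surface and for every $k\ge2$, there is a smooth potential $V$ with $\Ind(V)=k$ and $\Null(V)=k+1$.
\end{ThI}

In particular $m_k(\Sigma)$ grows linearly in $k$ on every closed surface. The case $V=0$ of Theorem \ref{main} gives:

\begin{CoI}\label{laplace}
For every smooth metric on $S^2$ and every $k\ge2$, the $k$-th positive eigenvalue of the Laplace--Beltrami operator has multiplicity at most $k+1$.
\end{CoI}

\medskip
\textbf{Discussion.} Two functions $f_1,f_2$ in the kernel of $Q_V$ define a divergence-free current, which on $S^2$ has a stream function $\Theta$. Normalize $\min\Theta=0$ and set
\[
V_s=V+2\Delta\log(1+s\Theta),\qquad s\ge0 .
\]
The index and the nullity of $V_s$ do not depend on $s$. As $s\to\infty$ a bubble forms at each global minimum of $\Theta$, so there are at most $\Ind(V)$ such minima. If all global minima of all stream functions are non-degenerate, an $S^1$-equivariant Borsuk--Ulam argument turns this into a bound on the nullity. A degenerate minimum produces a bubble of index at least $3$. We show that it can be split off at a smaller cost in nullity than in index, and we conclude by induction.

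We take from \cite{DG} the combination of the global conservation law with the index count under bubbling, but we use none of its theorems. The deformation $V_s$ is a double Moutard transformation \cite{Mou}. Its matrix form is due to Athorne and Nimmo \cite{AN}, and Taimanov and Tsarev \cite{TT} used positive stream functions to construct smooth potentials with a kernel. Deformations with constant nullity and index were used by Ejiri \cite{Eji} for harmonic spheres; see also Karpukhin \cite{Kar}. Topological arguments on eigenspaces appear in \cite{Bes} and \cite{Sev}.

The passage from graphs to surfaces in Theorem \ref{lower} is Colin de Verdi\`ere's transversality method \cite{CdV1,CdV2}, for which we include a short proof. The new ingredient there is the graph. It joins a planar network to the mirror image of its dual, so that the kernel consists of discrete holomorphic functions in the sense of Duffin \cite{Duf}.

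\medskip
\textbf{Further directions.} The potentials in Theorem \ref{lower} are not constant. We do not know whether Corollary \ref{laplace} is sharp for large $k$ among Laplace--Beltrami operators alone; the round sphere shows that it is sharp for $k=2$ and $k=4$. In positive genus the currents have periods, and our upper bound does not apply.

\section{Preliminaries and notation}

Except in Section \ref{sec:lower}, $\Sigma=S^2$. Multiplying $h$ by a positive function and dividing $V$ by the same function does not change $Q_V$. We may therefore work on the Riemann sphere, and compute in a conformal coordinate $z$ with the flat metric. We write $\p=\p_z$ and $\pb=\p_{\bar z}$. We assume without loss of generality that $1<p<2$, and set
\[
q=\frac{2p}{2-p}>2,\qquad\alpha=1-\frac2q .
\]
The kernel $K_V$ of $Q_V$ consists of the real solutions of $\Delta f+Vf=0$. They belong to $W^{2,p}\subset W^{1,q}\subset C^{\alpha}$.

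The eigenvalues of $-\Delta-V$ depend continuously on $V\in L^p$. Hence $\Ind$ is lower semi-continuous and $\Ind+\Null$ is upper semi-continuous. In particular, \emph{the index is constant along any continuous path in $L^p$ with constant nullity.}

For $f,g\in K_V$ we have $\operatorname{div}(g\nabla f-f\nabla g)=0$. Since $S^2$ is simply connected, there is a \emph{stream function} $\Theta(f,g)$, unique up to a constant, with
\begin{equation}\label{stream}
d\Theta(f,g)=*(g\,df-f\,dg).
\end{equation}
Here $*dx=dy$ and $*dy=-dx$. In a conformal coordinate,
\begin{equation}\label{stream2}
\p\Theta(f,g)=i(f\,\p g-g\,\p f),\qquad\Delta\Theta(f,g)=2\det(\nabla f,\nabla g).
\end{equation}

The following local description of solutions is classical. We recall its proof in the appendix.

\begin{Prop}\label{local}
Every point is the centre of a conformal disc carrying a positive function $\varphi\in W^{2,p}$, with $\varphi(0)=1$, such that $F=f/\varphi$ is of class $C^{1,\alpha}$ for every $f\in K_V$. If $f\not\equiv0$, there is a non-zero homogeneous harmonic polynomial $P$, of degree $m\ge0$, such that
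\[
F=P+O(|z|^{m+\alpha}),\qquad\nabla F=\nabla P+O(|z|^{m-1+\alpha}).
\]
\end{Prop}

With $G=g/\varphi$, equation \eqref{stream} becomes
\begin{equation}\label{stream3}
d\Theta(f,g)=\varphi^2*(G\,dF-F\,dG).
\end{equation}
Thus stream functions are of class $C^1$. Their minima have a rigid shape.

\begin{Lm}\label{minima}
Let $f_1,f_2\in K_V$ be linearly independent, and let $\Theta=\Theta(f_1,f_2)$ have a local minimum at $z=0$, with $\Theta(0)=0$. There are an integer $m\ge1$ and a constant $c>0$ such that:
\begin{enumerate}
\item[i)] $\Theta=c|z|^{2m}+O(|z|^{2m+\alpha})$ and $\nabla\Theta=c\nabla|z|^{2m}+O(|z|^{2m-1+\alpha})$;
\item[ii)] $f_a=O(|z|^m)$ and $\nabla\Theta(g,f_a)=O(|z|^{m-1})$, for $a=1,2$ and all $g\in K_V$;
\item[iii)] the function $\Delta\log\Theta$, defined on a small punctured disc, lies in $L^{\tilde p}$ for some $\tilde p>1$;
\item[iv)] if $m=1$, then $\det(\nabla F_1,\nabla F_2)(0)>0$, where $F_a=f_a/\varphi$.
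\end{enumerate}
\end{Lm}

We call $m$ the \emph{order} of the minimum. By i), each such $\Theta$ has finitely many global minima.

\begin{pf}{Lemma \ref{minima}}
Subtracting a multiple of $f_1$ from $f_2$ does not change $\Theta$. We may thus assume that the leading polynomials $P_1,P_2$, of degrees $m_1,m_2$, are linearly independent. By \eqref{stream3},
\[
d\Theta=d\Theta_0+O(|z|^{m_1+m_2-1+\alpha}),\qquad\Theta_0=\frac{P_1\p_\theta P_2-P_2\p_\theta P_1}{m_1+m_2}.
\]
Here $\theta=\arg z$, and $\Theta_0$ is the homogeneous primitive of $*(P_2\,dP_1-P_1\,dP_2)$. It is not zero, because $P_2/P_1$ is not constant.

If $m_1\ne m_2$, then $\Theta_0$ has mean zero on circles and changes sign. This is impossible at a minimum. Hence $m_1=m_2=m\ge1$. The Wronskian of two trigonometric functions of frequency $m$ is constant, so $\Theta_0=c|z|^{2m}$, and necessarily $c>0$. This gives i) and iv), and ii) follows from \eqref{stream3}.

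Finally, \eqref{stream2} yields
\[
\Delta\Theta=c\,\Delta|z|^{2m}+O\big(|z|^{2m-2+\alpha}+|\nabla\varphi|\,|z|^{2m-1}\big).
\]
Since $\log|z|$ is harmonic, $\Delta\log\Theta=O(|z|^{\alpha-2}+|\nabla\varphi|/|z|)$. As $\nabla\varphi\in L^q$ with $q>2$, this proves iii).
\end{pf}

\section{Bubbling at constant index and nullity}

\subsection{The Moutard transformation}

Fix $x_0\in S^2$. Let $\bff=(f_1,\dots,f_N)^t$ be a column of linearly independent elements of $K_V$. Let $T=(\Theta(f_a,f_b))_{a,b}$ be the skew-symmetric matrix of their stream functions, normalized by $T(x_0)=0$.

\begin{Prop}\label{moutard}
Let $M$ be a constant real skew-symmetric matrix such that $\det(I+tTM)>0$ on $S^2$ for all $t\in[0,1]$. Set
\[
R=(I+TM)^{-1},\qquad V_M=V+\Delta\log\det(I+TM).
\]
Then $V_M\in L^p$. The components of $R\bff$ are linearly independent elements of $K_{V_M}$, and $RT$ is their matrix of stream functions. Moreover
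\[
\Ind(V_M)=\Ind(V),\qquad\Null(V_M)=\Null(V).
\]
\end{Prop}

\begin{pf}{Proposition \ref{moutard}}
\step{Step 1: the equation.}
Set $\bfg=R\bff$, $B=MR$ and $\ell=\frac12\log\det(I+TM)$. The matrix $B$ is skew-symmetric, so $\bff^tB\bff=0$. We have
\[
\p T=i(\bff\,\p\bff^t-\p\bff\,\bff^t),\qquad\p R=-R\,\p T\,B,\qquad\p\ell=\tfrac12\operatorname{tr}(B\,\p T)=i\,\p\bff^tB\bff .
\]
It follows that $(\p R)\bff=-\bfg\,\p\ell$. Hence
\begin{equation}\label{first}
\p\bfg+\bfg\,\p\ell=R\,\p\bff,\qquad\pb\bfg+\bfg\,\pb\ell=R\,\pb\bff .
\end{equation}
Put $\tau=i\,\p\bff^tB\,\pb\bff$. Differentiate $\p\ell=i\,\p\bff^tM\bfg$, using \eqref{first} and the fact that $\pb\p\bff$ is parallel to $\bff$. This gives
\begin{equation}\label{ell}
\pb\p\ell=\tau-|\p\ell|^2 .
\end{equation}
The right-hand side lies in $L^{q/2}\subset L^p$ and depends continuously on $M$. Next,
\[
(\pb R)\,\p\bff=iR(\bff\,\pb\bff^t-\pb\bff\,\bff^t)B\,\p\bff=-\tau\bfg+\p\ell\,R\,\pb\bff .
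\]
We apply $\pb$ to the first equation of \eqref{first} and use the second one:
\[
\pb\p\bfg+\bfg\,\pb\p\ell=R\,\pb\p\bff+(|\p\ell|^2-\tau)\,\bfg .
\]
By \eqref{ell}, this is $\Delta\bfg+(V+2\Delta\ell)\bfg=0$. The product rule applies throughout, since $\bff\in W^{2,p}$ and $R\in C^1$.

Finally $R^t=I-BT$, and so by \eqref{first}
\[
\p(RT)=R\,\p T\,R^t=i(\bfg\,\p\bfg^t-\p\bfg\,\bfg^t).
\]
Thus $RT$ is the matrix of stream functions of $\bfg$ that vanishes at $x_0$.

\step{Step 2: nullity and index.}
Suppose that $c^t\bfg=0$ for a constant vector $c$. Then $c^tRT$ is constant, hence zero. Since $R=I-RTM$, we get $c^tR=c^t$. Therefore $c^t\bff=0$ and $c=0$. So the components of $\bfg$ are independent.

Completing $\bff$ to a basis of $K_V$ and padding $M$ with zeros does not change $V_M$. Hence $\Null(V_M)\ge\Null(V)$. So far we have only used $\det(I+TM)>0$. Apply the same construction to $V_M$, $\bfg$ and $-M$. Since $I-RTM=R$, the resulting potential is $V$, which gives the opposite inequality.

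The path $t\mapsto V_{tM}$ is therefore continuous in $L^p$ with constant nullity, and its index is constant.
\end{pf}

\subsection{Index and nullity in the limit}

Let $f_1,f_2\in K_V$ be independent, and normalize $\Theta=\Theta(f_1,f_2)$ by $\min\Theta=0$. Let $x_0,\dots,x_j$ be its global minima, with orders $m_0,\dots,m_j$. All stream functions are normalized to vanish at $x_0$. We define the \emph{rank} $r$ of the pair $(f_1,f_2)$ as the dimension of the span of the linear forms
\begin{equation}\label{forms}
K_V\ni g\longmapsto\Theta(g,f_a)(x_i),\qquad a=1,2,\quad i=1,\dots,j .
\end{equation}
Away from the minima we set $V_\infty=V+2\Delta\log\Theta$. By Lemma \ref{minima}, $V_\infty\in L^{\tilde p}(S^2)$ for some $\tilde p>1$.

\begin{Prop}\label{bubbling}
With this notation,
\begin{align}
\Ind(V)&\ge\Ind(V_\infty)+\sum_{i=0}^j(2m_i-1),\label{indineq}\\
\Null(V)&\le\Null(V_\infty)+2+r.\label{nullineq}
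\end{align}
\end{Prop}

\begin{pf}{Proposition \ref{bubbling}}
Take $M_{21}=-M_{12}=s\ge0$ in Proposition \ref{moutard}, with all other entries zero. Then $\det(I+TM)=(1+s\Theta)^2$. So $V_s=V+2\Delta\log(1+s\Theta)$ has the same index as $V$. As $s\to\infty$, $V_s\to V_\infty$ in $L^p_{loc}$ away from the minima.

\step{Step 1: the index.}
Centre a coordinate $z$ at a minimum of order $m$. Let $c$ be as in Lemma \ref{minima}, and set $\delta=(cs)^{-1/(2m)}$. For $w\in C_c^\infty(\C)$ put $w_s(z)=w(z/\delta)$. Then
\[
Q_{V_s}(w_s)=\int|\nabla w_s|^2-Vw_s^2+4w_s\nabla w_s\cdot\nabla\log(1+s\Theta).
\]
By Lemma \ref{minima} i), $s\Theta(\delta y)\to|y|^{2m}$ in $C^1_{loc}(\C)$. With $y=e^{t+i\theta}$ we obtain
\[
Q_{V_s}(w_s)\longrightarrow\int_\C|\nabla w|^2-2w^2\Delta\log(1+|y|^{2m})=\int\Big(w_t^2+w_\theta^2-\frac{2m^2}{\cosh^2(mt)}\,w^2\Big)dt\,d\theta .
\]
The function $1/\cosh(mt)$ is an eigenfunction of $-\p_t^2-2m^2/\cosh^2(mt)$ with eigenvalue $-m^2$. So the limit form is negative definite on its products with the trigonometric polynomials of degree less than $m$. This space has dimension $2m-1$, and it stays negative after a cut-off at large $|t|$.

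Points have zero capacity. Hence $Q_{V_\infty}$ is negative definite on a space of dimension $\Ind(V_\infty)$ consisting of smooth functions that vanish near the minima. For large $s$, the form $Q_{V_s}$ is negative definite on this space and on the $j+1$ rescaled spaces above. Their supports are disjoint, and \eqref{indineq} follows.

\step{Step 2: the nullity.}
Let $K'\subset K_V$ be the common kernel of the forms \eqref{forms}. It has codimension $r$ and contains $f_1$ and $f_2$. For $g\in K'$, Proposition \ref{moutard} shows that
\[
g_s=g+\frac{s}{1+s\Theta}\big(\Theta(g,f_1)f_2-\Theta(g,f_2)f_1\big)
\]
belongs to $K_{V_s}$. Away from the minima it converges locally uniformly to
\[
g_\infty=g-af_1-bf_2,\qquad a=\frac{\Theta(g,f_2)}{\Theta},\quad b=-\frac{\Theta(g,f_1)}{\Theta},
\]
and $\Delta g_\infty+V_\infty g_\infty=0$ there.

Since $g\in K'$, Lemma \ref{minima} ii) gives $\Theta(g,f_1),\Theta(g,f_2)=O(|z|^{m_i})$ near $x_i$. Thus $g_\infty$ is bounded. Near $x_i$ it differs from a $W^{2,\tilde p}$ solution of $\Delta w=-V_\infty g_\infty$ by a bounded harmonic function on a punctured disc. The singularities are therefore removable, and $g_\infty\in K_{V_\infty}$.

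Suppose that $g_\infty=0$, and put $\sigma=f_1\,da+f_2\,db$. Inserting $g=af_1+bf_2$ in \eqref{stream} gives
\[
d(a\Theta)=a\,d\Theta+f_2*\sigma,\qquad d(b\Theta)=b\,d\Theta-f_1*\sigma .
\]
So $\Theta\,da=f_2*\sigma$ and $\Theta\,db=-f_1*\sigma$. Consequently $\Theta\sigma=0$, and $a,b$ are constant. The kernel of $g\mapsto g_\infty$ is thus contained in the span of $f_1,f_2$, which proves \eqref{nullineq}.
\end{pf}

\subsection{Removing superfluous minima}

A priori $r$ can be as large as $2j$. This is too large to be balanced by \eqref{indineq}. A second, small, transformation corrects this.

\begin{Prop}\label{ties}
In the setting above, there are a potential $\tilde V\in L^p$ with the same index and nullity as $V$, a subset $J\subset\{1,\dots,j\}$, and an independent pair in $K_{\tilde V}$ with the following properties. The global minima of its stream function are the points $x_i$, $i\in J\cup\{0\}$, with the same orders $m_i$. Its rank is at most $|J|$.
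\end{Prop}

\begin{pf}{Proposition \ref{ties}}
Complete $f_1,f_2$ to a basis $\bff$ of $K_V$. Let $u(x)$ and $v(x)$ be the first two columns of $T(x)$. In this basis, the vectors $u(x_i),v(x_i)$ represent the forms \eqref{forms}. For $J\subset\{1,\dots,j\}$ set
\[
W_J=\operatorname{span}\{u(x_i),v(x_i):i\in J\}.
\]
Choose $J$ maximal for inclusion among the sets with $\dim W_J\le|J|$; the empty set is one of them. Let $\Pi$ be the orthogonal projection onto $W_J^\perp$.

\step{Claim.} \emph{The convex hull of the bivectors $\Pi u(x_i)\wedge\Pi v(x_i)$, $i\in\{1,\dots,j\}\setminus J$, does not contain $0$.}

Otherwise $\sum_{i\in J'}t_i\,\Pi u(x_i)\wedge\Pi v(x_i)=0$, with $t_i>0$ and $J'$ non-empty and disjoint from $J$. This says that the image of
\[
W_J^\perp\ni c\longmapsto\big(c\cdot u(x_i),\,c\cdot v(x_i)\big)_{i\in J'}\in(\R^2)^{J'}
\]
is isotropic for the symplectic form $\sum t_i\,d\xi_i\wedge d\eta_i$. Its dimension, which is $\dim W_{J\cup J'}-\dim W_J$, is then at most $|J'|$. This contradicts the maximality of $J$ and proves the claim.

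\smallskip
By separation there is a skew-symmetric matrix $M=\Pi M\Pi$ with
\begin{equation}\label{sep}
u(x_i)^tMv(x_i)>0\qquad\text{for all }i\in\{1,\dots,j\}\setminus J .
\end{equation}
Apply Proposition \ref{moutard} to $\eps M$, with $\eps>0$ small, and set $\tilde V=V_{\eps M}$. Now $R=(I+\eps TM)^{-1}$. The first two components of $R\bff$ have the stream function
\[
\tilde\Theta=(RT)_{12}=\Theta+\eps\,u^tMv-\eps^2\,u^tMRTMv .
\]

Let $i\in J\cup\{0\}$. Then $\Pi u$ and $\Pi v$ vanish at $x_i$, so they are $O(|z|^{m_i})$ by Lemma \ref{minima} ii). Hence $|\tilde\Theta-\Theta|\le C\eps\,\Theta$ on a fixed neighbourhood of $x_i$. On fixed neighbourhoods of the other points $x_i$, \eqref{sep} gives $\tilde\Theta>0$ for small $\eps$. On the rest of the sphere $\Theta$ has a positive lower bound. So the global minima of $\tilde\Theta$ and their orders are as stated.

For $i\in J$ we have $Mu(x_i)=Mv(x_i)=0$. The first two columns of $RT$ at $x_i$ are therefore still $u(x_i)$ and $v(x_i)$. Since $R\bff$ is a basis of $K_{\tilde V}$, the new rank is $\dim W_J\le|J|$.
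\end{pf}

\section{Potentials with large nullity}\label{sec:lower}

Let $G$ be a finite connected simple graph. A \emph{$G$-form} is a quadratic form $A(t)=\sum A_{ab}t_at_b$, in variables indexed by the vertices, with $A_{ab}<0$ if $ab$ is an edge and $A_{ab}=0$ for all other $a\ne b$. The diagonal is arbitrary. We call $A$ \emph{transversal} if the monomials $t_a^2$, together with the monomials $t_at_b$ for edges $ab$, span all quadratic forms on $\ker A$. This is the strong Arnold hypothesis of \cite{CdV2}.

\subsection{A planar form of index $k$ and nullity $k+1$}

Consider a connected graph $\Gamma$ embedded in the closed disc, which meets the circle exactly in $k$ of its vertices. Given conductances $c_e>0$, its \emph{response} $\Lambda_c$ is the quadratic form on $\R^k$ obtained by minimizing $\sum_{e=ab}c_e(x_b-x_a)^2$ with prescribed boundary values. It descends to $\R^k$ modulo constants. We use the following consequence of the characterization of response matrices.

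\begin{Th}[\cite{CGV,CIM}]\label{networks}
For every $k\ge2$ there is such a graph $\Gamma$ whose responses, as $c$ varies, fill a non-empty open set of quadratic forms on $\R^k$ modulo constants.
\end{Th}

\begin{Prop}\label{graph}
For every $k\ge2$ there are a planar graph $G$ and a transversal $G$-form of index $k$ and nullity $k+1$.
\end{Prop}

\begin{pf}{Proposition \ref{graph}}
Take $\Gamma$ as in Theorem \ref{networks}. By Sard's theorem we can fix $c$ at which $c\mapsto\Lambda_c$ is a submersion.

\step{Step 1: the Cauchy--Riemann form.}
Attach a variable $x_a$ to each vertex of $\Gamma$, and a variable $y_F$ to each face in the disc. Let $x_1,\dots,x_k$ belong to the boundary vertices, in counterclockwise order, with indices modulo $k$. Let $y_i$ belong to the face along the arc from vertex $i$ to vertex $i+1$. These $k$ faces are distinct, because $\Gamma$ is connected.

Orient each edge $e$. Let $d_ex$ be the value of $x$ at its head minus the value at its tail. Let $d_ey$ be the value of $y$ on its left minus the value on its right. Summing the increments of $x$ around each face gives $\sum_ed_ex\,d_ey=\sum_iy_i(x_i-x_{i+1})$. Hence
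\begin{align*}
A'(x,y)&:=\sum_ec_e^{-1}\big(c_e\,d_ex+d_ey\big)^2\\
&\phantom{:}=\sum_ec_e(d_ex)^2+\sum_ec_e^{-1}(d_ey)^2+2\sum_{i=1}^ky_i(x_i-x_{i+1}).
\end{align*}
The equations $d_ey=-c_e\,d_ex$ can be solved for $y$ exactly when $x$ is harmonic at the interior vertices. The solution is then unique up to a constant. Thus $A'\ge0$, and $x_1,\dots,x_k,y_1$ are linear coordinates on $\ker A'$.

\step{Step 2: correcting the signs.}
The only positive off-diagonal terms of $A'$ are the $2x_iy_i$. Introduce new variables $z_1,\dots,z_k$, and set
\[
A(x,y,z)=A'(x,y)-\sum_{i=1}^k(x_i+y_i+z_i)^2 .
\]
This form has index $k$ and nullity $k+1$, and $z_i=-x_i-y_i$ on its kernel. The terms $x_iy_i$ cancel, and all the remaining off-diagonal coefficients are negative.

So $A$ is a $G$-form, where $G$ is the union of $\Gamma$, of the dual graph $\Gamma^*$, and of the cycle
\[
x_1,\,z_1,\,y_1,\,x_2,\,z_2,\,y_2,\,\dots,\,x_k,\,z_k,\,y_k .
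\]
Here loops are deleted and parallel edges are merged. The graph $G$ is planar: draw the cycle on the equator, $\Gamma$ in one hemisphere, and the mirror image of $\Gamma^*$ in the other.

\step{Step 3: transversality.}
Let $\mathcal S$ be the span of the allowed monomials, restricted to $\ker A$. The derivative of $\Lambda_c$ with respect to $c_e$ is $(d_ex)^2$, evaluated on the harmonic extension. By the choice of $c$, the space $\mathcal S$ contains all quadratic forms in $x_1,\dots,x_k$ that are invariant under adding a constant. Together with the $x_i^2$, these span all quadratic forms in $x_1,\dots,x_k$.

On the kernel, $x_iz_i=-x_i^2-x_iy_i$, and $y_i-y_1$ is linear in $x_1,\dots,x_k$. Hence $x_iy_1\in\mathcal S$ for every $i$. Finally $y_1^2\in\mathcal S$. So $A$ is transversal.
\end{pf}

\subsection{From the graph to the surface}

\begin{pf}{Theorem \ref{lower}}
Let $G$ and $A$ be given by Proposition \ref{graph}.

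\step{Step 1: normalization and stability.}
The lowest eigenvalue of $A$ is negative. By the Perron--Frobenius theorem it has a positive eigenvector $\xi$. After the substitution $t_a\mapsto\xi_at_a$ we have
\begin{equation}\label{normal}
A(t)=\sum_{e=ab}\gamma_e(t_a-t_b)^2-\sum_a\mu_at_a^2,\qquad\gamma_e>0,\quad\mu_a>0 .
\end{equation}
Every nearby $G$-form can be written in the same way.

By transversality there is an affine family of $G$-forms $A_\beta$, indexed by a small closed ball $\mathcal B$ of quadratic forms on $\ker A$, with $A_0=A$ and $A_\beta|_{\ker A}=\beta$. Fix a complement of $\ker A$. For a form $\tilde A$ near $A$, let $S(\tilde A)$ be the Schur complement on $\ker A$ of the non-degenerate block on this complement. If $S(\tilde A)=0$, then $\tilde A$ has index $k$ and nullity $k+1$.

We have $S(A_\beta)=\beta+O(|\beta|^2)$. After shrinking $\mathcal B$, Brouwer's theorem gives the following. \emph{Every continuous family of quadratic forms on $\mathcal B$ that is uniformly close enough to $(A_\beta)$ contains a form of index $k$ and nullity $k+1$.}

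\step{Step 2: the model on $\Sigma$.}
Draw $G$ in a conformal chart of $\Sigma$ and thicken it. We obtain disjoint closed Lipschitz discs $D_a$ for the vertices, and disjoint closed Euclidean squares $N_e$ for the edges. For $e=ab$, the neck $N_e$ meets $D_a$ and $D_b$ along two opposite sides, and meets no other disc.

Fix smooth probability densities $\rho_a$ supported in $D_a$. Given $\eps>0$, choose smooth functions $\chi_a\ge\mathbf 1_{D_a}$ and $\chi_e\ge\mathbf 1_{N_e}$, within $\eps^2$ in $L^1$ of these indicator functions. With the coefficients \eqref{normal} of $A_\beta$, set
\[
\sigma=\eps+\frac1\eps\sum_a\chi_a+\sum_e\gamma_e\chi_e,\qquad\rho=\sum_a\mu_a\rho_a,\qquad E(g)=\int_\Sigma\big(\sigma|dg|_h^2-\rho g^2\big)\,dvol_h .
\]

For $g\in W^{1,2}(\Sigma)$ put $t_a=\int\rho_ag$ and $d^2=\sum_a\int_{D_a}|dg|^2$. By the Poincar\'e and trace inequalities, $\int\rho_ag^2\le t_a^2+Cd^2$, and the mean of $g$ on the side $N_e\cap D_a$ differs from $t_a$ by at most $Cd$. The Dirichlet integral over a square is at least the squared difference of the means on two opposite sides. Therefore
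\begin{equation}\label{coercive}
E(g)\ge A_\beta(t)-Cd|t|+\Big(\frac1\eps-C\Big)d^2+\eps\int_\Sigma|dg|^2\ge A_\beta(t)-C\eps|t|^2+\eps\int_\Sigma|dg|^2
\end{equation}
for small $\eps$, with constants independent of $\eps$ and $\beta$.

In particular $E$ is coercive on the subspace $\{t=0\}$. So $E$ has the same index and nullity as the finite-dimensional form
\[
A^\eps_\beta(t)=\min\Big\{E(g):\int\rho_ag=t_a\text{ for all }a\Big\},
\]
which depends continuously on $\beta$.

Now test with a Lipschitz function that equals $t_a$ on $D_a$, is affine on each $N_e$, depends linearly on $t$, and does not depend on $\eps$. This gives $A^\eps_\beta(t)\le A_\beta(t)+C\eps|t|^2$. Together with \eqref{coercive}, it shows that $A^\eps_\beta\to A_\beta$ uniformly on $\mathcal B$. By Step 1 we can choose $\eps$ and $\beta$ such that $E$ has index $k$ and nullity $k+1$. Finally,
\[
E(g)=Q_V(\sqrt\sigma\,g)\qquad\text{for}\qquad V=\frac\rho\sigma-\frac{\Delta_h\sqrt\sigma}{\sqrt\sigma}\in C^\infty(\Sigma),
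\]
and the theorem follows.
\end{pf}

\section{Main theorem}

We need one topological fact. Let $K$ be a Euclidean space of dimension $\nu\ge3$, and let
\[
X=\{\psi=f_1+if_2:\ f_1,f_2\in K\text{ orthonormal}\}.
\]
A continuous function $s:X\to\C$ has \emph{weight} $d$ if $s(e^{i\theta}\psi)=e^{id\theta}s(\psi)$.

\begin{Lm}\label{borsuk}
If $N$ functions of positive integer weights have no common zero on $X$, then $\nu\le N+1$.
\end{Lm}

\begin{pf}{Lemma \ref{borsuk}}
The quotient $X/S^1$ is the smooth quadric in $\C P^{\nu-1}$. Its hyperplane class $H$ satisfies $H^{\nu-2}\ne0$ in rational cohomology. The functions, of weights $d_1,\dots,d_N$, form a nowhere vanishing section of $\bigoplus_l\mathcal O(d_l)$. So the Euler class $d_1\cdots d_N\,H^N$ is zero, which forces $N\ge\nu-1$.
\end{pf}

\begin{pf}{Theorem \ref{upper}}
Set $k=\Ind(V)$ and $\nu=\Null(V)$. We may assume $\nu\ge3$. We argue by induction on $k$, for all exponents $p>1$ at once. By \eqref{indineq}, the stream function of an independent pair has at most $k$ global minima. In particular $k\ge1$.

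\step{Step 1: minima of higher order.}
Suppose that some independent pair has a global minimum $x_0$ of order $m_0\ge2$. Apply Proposition \ref{ties}, and then apply Proposition \ref{bubbling} to the new pair. We obtain a potential $\tilde V_\infty\in L^{\tilde p}$, $\tilde p>1$, with
\[
k\ge\Ind(\tilde V_\infty)+3+|J|,\qquad\nu\le\Null(\tilde V_\infty)+2+|J| .
\]
The induction hypothesis gives $\Null(\tilde V_\infty)\le\Ind(\tilde V_\infty)+2$. Hence $\nu\le k+1$.

From now on we assume that all global minima, for all independent pairs, have order $1$.

\step{Step 2: following the lowest zeros.}
Choose a scalar product on $K=K_V$. For $\psi=f_1+if_2\in X$ let $\Theta_\psi=\Theta(f_1,f_2)$, normalized by $\min\Theta_\psi=0$. It is jointly continuous in $\psi$ and in the point, and $\Theta_{e^{i\theta}\psi}=\Theta_\psi$.

By Proposition \ref{local}, $\psi$ is differentiable at each of its zeros $x$, with $d\psi=\varphi\,d(\psi/\varphi)$ there. Denote by $\xi(\psi,x)$ the $(1,0)$-part of this differential. It is continuous on the set of pairs $(\psi,x)$ with $\psi(x)=0$. Consider the compact sets
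\[
Z_\delta=\{(\psi,x)\in X\times S^2:\ \psi(x)=0,\ \Theta_\psi(x)\le\delta\}.
\]
By Lemma \ref{minima} ii), $Z_0$ is the set of all global minima. At its points the $C^1$ map $\psi/\varphi$ has positive Jacobian, by Lemma \ref{minima} iv). By compactness we can fix $\delta>0$ such that this remains true on $Z_\delta$. In particular $\xi\ne0$ on $Z_\delta$.

Each $\psi$ has finitely many zeros with $\Theta_\psi\le\delta$. By the implicit function theorem, they extend to continuous families of zeros of the nearby elements of $X$. By compactness of $Z_\delta$, these families contain all the zeros of level at most $\delta$ of the nearby elements.

Give each such zero $x$ the mass $\delta-\Theta_\psi(x)$. Label the zeros $x_1,x_2,\dots$ so that their masses satisfy $w_1\ge w_2\ge\cdots$, and extend this sequence by zeros. By the preceding paragraph, each $w_l$ is a continuous $S^1$-invariant function on $X$. Where $w_l>w_{l+1}$, the unordered set $\{x_1,\dots,x_l\}$ is well defined and varies continuously. There is at least one global minimum and there are at most $k$, so
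\begin{equation}\label{gap}
w_1=\delta>w_{k+1}\qquad\text{on }X .
\end{equation}

\step{Step 3: equivariant functions.}
In an affine coordinate on the Riemann sphere, write $z_a=z(x_a)$ and $\xi(\psi,x_a)=\xi_a\,dz$. The quantity $\xi_a\xi_b(z_a-z_b)^2$ is invariant under M\"obius changes of coordinate. It is therefore well defined, bounded, and non-zero for $a\ne b$. For $l\ge4$ set
\[
s_l(\psi)=(w_l-w_{l+1})\prod_{1\le a<b\le l}\xi_a\xi_b(z_a-z_b)^2,
\]
with $s_l=0$ where $w_l=w_{l+1}$. This function is continuous, has weight $l(l-1)$, and is non-zero exactly where $w_l>w_{l+1}$.

Next, evaluate the covectors $\xi(\psi,x_a)$ on the global holomorphic vector fields $\p_z$, $z\p_z$, $z^2\p_z$, and set
\[
n(\psi)=\sum_a(w_a-w_4)_+\ \xi_a\,(1,z_a,z_a^2)\in\C^3 .
\]
The three components are continuous of weight $1$. At most three terms of the sum are non-zero. They are linearly independent, by the Vandermonde determinant. Hence $n\ne0$ wherever $w_1>w_4$.

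\step{Step 4: conclusion.}
If $k\ge3$, then by \eqref{gap} the three components of $n$ and the functions $s_4,\dots,s_k$ have no common zero. These are $k$ functions, so Lemma \ref{borsuk} gives $\nu\le k+1$.

If $k=2$, then $n$ never vanishes, and $\nu\le4$.

If $k=1$, then $x_1$ is continuous on all of $X$. The fields $\p_z$ and $z^2\p_z$ have no common zero. Evaluating $\xi(\psi,x_1)$ on them gives two functions of weight $1$ without a common zero, and $\nu\le3$.

This completes the induction.
\end{pf}

\begin{pf}{Theorem \ref{main}}
Let $k\ge2$, and let $\lambda=\lambda_k$ be an eigenvalue of $-\Delta_h-V$ on $S^2$. Its multiplicity is $\nu=\Null(V+\lambda)$, and $j=\Ind(V+\lambda)$ is at most $k$.

If $j\ge3$, Theorem \ref{upper} gives $\nu\le j+1$. If $j\le1$, it gives $\nu\le3$. If $j=2$, then $\lambda=\lambda_2$, and $\nu\le3$ by the case $k=2$ of Theorem \ref{known}. In all cases $\nu\le k+1$.

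For the potential of Theorem \ref{lower} we have $\lambda_{k-1}<\lambda_k=\dots=\lambda_{2k}=0$. So the bound is attained.
\end{pf}

\appendix
\section{Proof of the local expansion}

\begin{pf}{Proposition \ref{local}}
We use the similarity principle of Bers and Vekua \cite{Vek}. Let $\mathcal G$ be the Dirichlet Green operator of $-\Delta$ on a small disc. The map $w\mapsto\mathcal G(Vw)$ has norm less than $1/2$ on $C^0$. So $\varphi=1+\mathcal G(V\varphi)$ has a positive solution $\varphi\in W^{2,p}$. We rescale it so that $\varphi(0)=1$.

For $f\in K_V$, the real function $F=f/\varphi$ solves $\operatorname{div}(\varphi^2\nabla F)=0$. Thus $w=\p F\in W^{1,p}$ satisfies
\[
\pb w=-\frac{\pb\varphi}{\varphi}\,w-\frac{\p\varphi}{\varphi}\,\bar w=:\kappa w,\qquad\kappa\in L^q,
\]
where we set $\kappa=0$ on $\{w=0\}$. Let $\omega\in W^{1,q}\subset C^\alpha$ be the Cauchy transform of $\kappa$. Then $e^{-\omega}w$ is holomorphic. Hence $F\in C^{1,\alpha}$ on a smaller disc. Moreover, either $F$ is constant, or
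\[
\p F=z^{l-1}\big(c+O(|z|^\alpha)\big)\qquad\text{with }l\ge1,\ c\ne0 .
\]

If $f$ vanishes on an open subset of the disc, it therefore vanishes on the whole disc. By connectedness it then vanishes on $S^2$. So let $f\not\equiv0$. If $f(0)\ne0$, the expansion holds with $P=f(0)$ and $m=0$. If $f(0)=0$, then $F$ is not constant, and integration gives the expansion with $m=l$ and $P=2\operatorname{Re}(cz^l)/l$.
\end{pf}

\begin{thebibliography}{99}

\bibitem{AN} Athorne, C.; Nimmo, J. J. C. \emph{On the Moutard transformation for integrable partial differential equations.} Inverse Problems 7 (1991), 809--826.

\bibitem{BH} B\'erard, P.; Helffer, B. \emph{Upper bounds on eigenvalue multiplicities for spheres and plane domains revisited.} arXiv:2202.06587.

\bibitem{Bes} Besson, G. \emph{Sur la multiplicit\'e de la premi\`ere valeur propre des surfaces riemanniennes.} Ann. Inst. Fourier 30 (1980), 109--128.

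\bibitem{Che} Cheng, S.-Y. \emph{Eigenfunctions and nodal sets.} Comment. Math. Helv. 51 (1976), 43--55.

\bibitem{CdV1} Colin de Verdi\`ere, Y. \emph{Construction de laplaciens dont une partie finie du spectre est donn\'ee.} Ann. Sci. \'Ecole Norm. Sup. (4) 20 (1987), 599--615.

\bibitem{CdV2} Colin de Verdi\`ere, Y. \emph{Sur une hypoth\`ese de transversalit\'e d'Arnold.} Comment. Math. Helv. 63 (1988), 184--193.

\bibitem{CGV} Colin de Verdi\`ere, Y.; Gitler, I.; Vertigan, D. \emph{R\'eseaux \'electriques planaires II.} Comment. Math. Helv. 71 (1996), 144--167.

\bibitem{CIM} Curtis, E. B.; Ingerman, D.; Morrow, J. A. \emph{Circular planar graphs and resistor networks.} Linear Algebra Appl. 283 (1998), 115--150.

\bibitem{DG} Da Lio, F.; Gianocca, M. \emph{Morse index stability for the Ginzburg--Landau approximation.} arXiv preprint, June 2024.

\bibitem{DGR} Da Lio, F.; Gianocca, M.; Rivi\`ere, T. \emph{Morse index stability for critical points to conformally invariant Lagrangians.} arXiv:2212.03124.

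\bibitem{Duf} Duffin, R. J. \emph{Potential theory on a rhombic lattice.} J. Combinatorial Theory 5 (1968), 258--272.

\bibitem{Eji} Ejiri, N. \emph{The boundary of the space of full harmonic maps of $S^2$ into $S^{2m}(1)$ and extra eigenfunctions.} Japan. J. Math. 24 (1998), 83--121.

\bibitem{HHN} Hoffmann-Ostenhof, M.; Hoffmann-Ostenhof, T.; Nadirashvili, N. \emph{On the multiplicity of eigenvalues of the Laplacian on surfaces.} Ann. Global Anal. Geom. 17 (1999), 43--48.

\bibitem{Kar} Karpukhin, M. \emph{Index of minimal spheres and isoperimetric eigenvalue inequalities.} Invent. Math. 223 (2021), 335--377.

\bibitem{KNPP} Karpukhin, M.; Nadirashvili, N.; Penskoi, A. V.; Polterovich, I. \emph{Conformally maximal metrics for Laplace eigenvalues on surfaces.} arXiv:2003.02871.

\bibitem{Kok} Kokarev, G. \emph{On multiplicity bounds for Schr\"odinger eigenvalues on Riemannian surfaces.} Anal. PDE 7 (2014), 1397--1420.

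\bibitem{Mou} Moutard, T. \emph{Sur la construction des \'equations de la forme $\frac1z\frac{d^2z}{dx\,dy}=\lambda(x,y)$ qui admettent une int\'egrale g\'en\'erale explicite.} J. \'Ecole Polytechnique 45 (1878), 1--11.

\bibitem{Nad} Nadirashvili, N. \emph{Multiple eigenvalues of the Laplace operator.} Math. USSR-Sb. 61 (1988), 225--238.

\bibitem{Sev} S\'evennec, B. \emph{Multiplicity of the second Schr\"odinger eigenvalue on closed surfaces.} Math. Ann. 324 (2002), 195--211.

\bibitem{TT} Taimanov, I. A.; Tsarev, S. P. \emph{Two-dimensional Schr\"odinger operators with fast decaying potential and multidimensional $L_2$-kernel.} Russian Math. Surveys 62 (2007), 631--633.

\bibitem{Vek} Vekua, I. N. \emph{Generalized analytic functions.} Pergamon Press, 1962.

\end{thebibliography}
\end{document}
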